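\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\F{{\cal F}}
\def\M{{\cal M}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Random Kicks and Non-Uniqueness in Law for Uniformly Elliptic Stochastic Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct systems of stochastic heat equations with a bounded, uniformly elliptic noise coefficient whose approximations by random kicks have two different limit points. Both are weak solutions, so uniqueness in law fails. Three components suffice for an autonomous coefficient. Two suffice if the coefficient depends on time or on space, and it can then be smooth in the unknown. As an application, we obtain a uniformly elliptic time-dependent stochastic differential equation in the plane that is not unique in law.
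\end{abstract}

\section{Introduction}

How regular must a non-degenerate noise coefficient be for a stochastic equation to determine the law of its solution? For diffusions this question is at the centre of the theory of martingale problems, see \cite{SV}. For stochastic partial differential equations (SPDEs) driven by space-time white noise, see \cite{W}, it is much less well understood.

\vskip 0.3cm
\noindent We study the system
\begin{eqnarray}
\partial_t u^i&=&\partial_x^2u^i+\sigma_i(t,x,u)\,\dot W^i,\qquad i=1,\dots,d,\label{eq:spde}\\
u(0,\cdot)&=&0,\nonumber
\end{eqnarray}
on the circle. Here $W^1,\dots,W^d$ are independent space-time white noises, and the $\sigma_i$ are Borel functions bounded away from zero and infinity.

For a scalar equation with a H\"older coefficient that may vanish, pathwise uniqueness holds above the exponent $3/4$ \cite{MP} and at this exponent \cite{LXY}. Below it even uniqueness in law can fail \cite{MMP}, but the counterexample relies on a zero of the coefficient. For uniformly elliptic coefficients, Han recently proved uniqueness in law for exponents above $2/3$, systems included \cite{H1}, and then treated every positive exponent \cite{H2}. This leaves the question whether uniform ellipticity is enough by itself.

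\vskip 0.3cm
Our purpose is to show that for systems it is not. Uniqueness in law fails for an autonomous coefficient $\sigma(u)$ when $d=3$. It also fails when $d=2$, for a coefficient $\sigma(t,u)$ or $\sigma(x,u)$ that is $C^\infty$ in $u$ for each fixed $t$ or $x$. See Theorem \ref{main}.

Our use of kicks follows Di Nunno and Zhang \cite{DZ}. They replace the Brownian noise of an SPDE by random kicks, prove tightness, and identify the limit points through the martingale problem. Only the averaged variance of the kicks survives in the limit, and uniqueness for the limiting equation then gives convergence. We use a similar scheme, with Gaussian kicks at regular times, to disprove uniqueness.

A coefficient that oscillates on a scale much finer than the kicks is seen by the kicked equation through its Lebesgue average. Oscillations on a much coarser scale are averaged differently, because the solution spends less time where its own variance is larger. The main difficulty is to quantify this bias for the heat equation without knowing that any of the intermediate equations has a unique solution. Once that is done, we use the bias to build a coefficient that amplifies a small perturbation from each scale to the next larger one. The size of the kicks selects the scale at which the perturbation enters, and two sequences of sizes lead to two different solutions.

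The closest earlier work concerns diffusions with measurable uniformly elliptic coefficients. These are unique in law on the line, and in the plane if the coefficients do not depend on time, see \cite{K} and \cite[Exercises 7.3.3 and 7.3.4]{SV}. Nadirashvili \cite{N} disproved uniqueness in dimension $d\geq3$, and Safonov \cite{S} developed his example. The idea of producing non-uniqueness from a structure repeated on infinitely many scales is theirs. Iterated layering is a classical device of homogenization theory \cite{T}. Our argument also applies to diffusions, and gives a time-dependent counterexample in the plane (Theorem \ref{plane}). We know of no earlier counterexample in that case, nor of one for (\ref{eq:spde}).

\vskip 0.3cm
Section 2 describes the equations, the kicks and the two ways in which a coefficient will be refined. Section 3 contains the limit theorems for these refinements, the construction, and the application to planar diffusions.

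\section{Framework}

Let $\T=\R/\Z$ and $Q=[0,1]\times\T$. Write $p_t$ and $P_t$ for the kernel and the semigroup of $\partial_x^2$. Put $\Gamma=[\frac14,4^m]$, where $m$ is a large integer to be fixed in Section 3. We treat three settings together. They differ in the choice of an auxiliary variable $\zeta$.

\vskip 0.2cm
\noindent{\bf (S.1)} $d=3$ and $\zeta=u^3(t,x)$. The third component has noise coefficient $1$.

\noindent{\bf (S.2)} $d=2$ and $\zeta=t$.

\noindent{\bf (S.3)} $d=2$ and $\zeta=x$.

\vskip 0.2cm
\noindent In each setting $\xi(t,x)=(\zeta,u^1(t,x),u^2(t,x))$. Points of $\R^3$ are written $(\zeta,z_1,z_2)$, and all sets and coefficients on $\R^3$ are $1$-periodic in $\zeta$. A {\it coefficient} is a Borel map $a=(a_1,a_2)$ on $\R^3$ with the following property.

\vskip 0.2cm
\noindent{\bf (H.1)} $a$ takes its values in $\Gamma^2$.

\vskip 0.2cm
\noindent We set $a_3=1$ and consider (\ref{eq:spde}) on $Q$ with $\sigma_i=\sqrt{a_i(\xi)}$. In (S.1) this equation is autonomous. Our coefficient will also have the following regularity.

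\vskip 0.2cm
\noindent{\bf (H.2)} There is a closed Lebesgue null set $Z\subset\R$ such that $a$ is $C^\infty$ on $(\R\setminus Z)\times\R^2$. For every $\zeta\in\R$, the function $a(\zeta,\cdot)$ is smooth with bounded derivatives of all orders.

\vskip 0.3cm
A {\it pair} $(u,b)$ is defined on a filtered probability space carrying independent $\F_t$-white noises $W^i$. It consists of a predictable field $b=(b_1,b_2)$ with values in $\Gamma^2$, and the continuous field
\begin{equation}\label{pair}
u^i(t,x)=\int_0^t\!\int_\T p_{t-s}(x-y)\sqrt{b_i(s,y)}\,W^i(ds,dy),\qquad b_3=1.
\end{equation}
A weak solution of (\ref{eq:spde}) is a pair with $b=a(\xi)$ almost everywhere. Let ${\cal B}$ be the set of $\Gamma^2$-valued elements of $L^\infty(Q;\R^2)$. It is compact and metrizable in the weak$^*$ topology. Denote by $\M$ the set of laws of pairs on $C(Q;\R^d)\times{\cal B}$. Solutions will be distinguished by
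\begin{equation}\label{J}
J=E\int_Qb_1=E\Big(\int_\T u^1(1,x)\,dx\Big)^2 ,
\end{equation}
which is continuous on $\M$ and depends only on the law of $u$.

\vskip 0.3cm
Let $1/\tau$ be an integer and $t_l=l\tau$. The {\it kicked equation} is defined as follows. The process $X^\tau$ starts from $0$ and solves the deterministic heat equation between the times $t_l$. At time $t_{l+1}$ its $i$th component jumps by
\begin{equation}\label{kick}
\int_{t_l}^{t_{l+1}}\!\int_\T p_{t_{l+1}-s}(x-y)\sqrt{a_i(\xi^\tau(s,y))}\,W^i(ds,dy).
\end{equation}
Here $\xi^\tau(s,y)$ is obtained from $\xi(s,y)$ on replacing $u(s,y)$ by $X^\tau(t_l,y)$. No regularity of $a$ is needed for this definition. Let $(u^\tau,b^\tau)$ be the pair with $b^\tau=a(\xi^\tau)$. Then
\begin{equation}\label{interp}
X^\tau(t)=P_{t-t_l}u^\tau(t_l),\qquad t_l\leq t<t_{l+1}.
\end{equation}

\vskip 0.3cm
Call a closed Lebesgue null set $N\subset\R^3$ {\it thin} if $E\int_Q1_N(\xi)=0$ for every pair. A {\it region} is an open set with thin boundary. A bounded Borel function is {\it regular} if it is continuous at each point outside some thin set. Values on thin sets do not affect what follows, and we do not specify them.

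A {\it box} is a product of two compact intervals, possibly reduced to points. A {\it constraint} $K$ assigns to each point of $\R^3$ a box whose endpoints are regular functions of that point. Let $\M(K)$ be the set of laws in $\M$ under which $b\in K(\xi)$ almost everywhere, and let $J(K)$ be the set of values of $J$ on $\M(K)$. A regular coefficient $a$ defines the constraint $\{a\}$.

Let $p^\infty_r$ be the heat kernel on $\R$, and put
$$v(r)=\int_0^r\|p^\infty_s\|_2^2\,ds,\qquad v^*(r,y)=\int_0^\infty\|p^\infty_{s+r}-p^\infty_s(\cdot-y)\|_2^2\,ds .$$
By Plancherel's identity $v^*$ is finite. Hence the absolute constant
\begin{equation}\label{c}
c=\frac12\int_0^\infty\!\int_\R p^\infty_r(y)^2e^{-(v(r)+v^*(r,y))/2}\,dy\,dr
\end{equation}
is positive. Also $c\leq\frac12\int_0^\infty e^{-v/2}dv=1$.

\vskip 0.3cm
The two examples below describe how a constraint $K$ will be refined to a constraint $K^\eps$ on a region $D$. Outside $D$ we keep $K^\eps=K$. We write $\chi(z)=\frac12(1+\cos z)$.

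\begin{example}\label{cut}
\rm {\bf (Cutting.)} Let $0=w_0\leq w_1\leq\dots\leq w_n=1$ be functions of the form $\alpha+\alpha'\cos(z_i/\eps')$, and let $B^1,\dots,B^n$ be boxes. Suppose that $K=\sum_l(w_l-w_{l-1})B^l$ on $D$. For $1/\eps$ an integer, put
$$K^\eps=B^l\quad\hbox{on}\quad D\cap\{w_{l-1}<\{\zeta/\eps\}<w_l\},$$
where $\{\zeta/\eps\}$ is the fractional part.
\end{example}

\begin{example}\label{osc}
\rm {\bf (Oscillation.)} Let $i\in\{1,2\}$ and let $B,B'$ be boxes. Denote by $1+\beta$ and $1+\beta'$ the midpoints of their $i$th sides, and by $e$ the larger half-length of these two sides. Assume that $\lambda:=|\beta|+|\beta'|+e\leq\frac14$. Let $H_i(B,B')$ be the smallest box containing all points $\pi b+(1-\pi)b'$ with $b\in B$, $b'\in B'$ and
\begin{equation}\label{pi}
\Big|\pi-\frac12+\frac c8(\beta-\beta')\Big|\leq e+\lambda^2 .
\end{equation}
Suppose that $K=H_i(B,B')$ on $D$. Put
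$$K^\eps=\chi(z_i/\eps)B+(1-\chi(z_i/\eps))B'\quad\hbox{on }D.$$
\end{example}

\section{Two limits of the kicked equation}

We begin with the limit theorems on which the construction rests. Constants denoted by $C$ may depend on $m$.

\begin{lemma}\label{compact}
The set $\M$ is compact.
\end{lemma}
\noindent{\bf Proof}. Since $b$ is bounded, Burkholder's inequality and the usual heat kernel estimates give
$$E|u(t,x)-u(s,y)|^n\leq C_n(|t-s|^{1/2}+|x-y|)^{n/2},\qquad n\geq2,$$
uniformly over all pairs. So $\M$ is tight. For smooth $\phi,\phi'$, the processes
$${\cal N}^i_t(\phi)=\langle u^i(t),\phi\rangle-\int_0^t\langle u^i(s),\partial_x^2\phi\rangle ds,\qquad
{\cal N}^i_t(\phi){\cal N}^j_t(\phi')-\delta_{ij}\int_0^t\!\int_\T\phi\phi'b_i$$
are martingales. They are continuous functions of $(u,b)$ and have uniformly bounded moments. They therefore remain martingales under any limit law, in the filtration generated by the past of $(u,b)$. Differentiation from the left in time gives a predictable version of $b$. By L\'evy's theorem, $W^i=\int b_i^{-1/2}d{\cal N}^i$ are independent white noises. The equivalence of the weak and mild formulations \cite{W} yields (\ref{pair}). $\blacksquare$

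\begin{lemma}\label{thin}
The following sets are thin: $Z\times\R^2$, where $Z$ is closed and null, and $\{\zeta/\eps-w\in\Z\}$, where $w$ is as in Example \ref{cut}. In particular, both refinements produce constraints.
\end{lemma}
\noindent{\bf Proof}. The first assertion is clear in (S.2) and (S.3). In (S.1) it holds because $u^3(t,x)$ is Gaussian. It also covers constant $w$.

For non-constant $w$, fix $t>0$ and $x$. The second set then confines $u(t,x)$ to countably many surfaces $\{\Phi=0\}$. Here $\Phi$ is one coordinate minus a $C^2_b$ function of the others. So it suffices to show that $Y=\Phi(u(t,x))$ is almost surely non-zero.

Given $\F_{t-h}$, the increment $u(t,x)-P_hu(t-h)(x)$ is centred. Its covariance is bounded above and below by multiples of $\sqrt h\,I$, and its fourth moment is at most $Ch$. We have $1\leq|\nabla\Phi|\leq C$. By Taylor's formula, for small $h$, the conditional variance of $Y$ is at least $\sqrt h/C$ and its conditional fourth central moment is at most $Ch$. Let $Y'$ be a conditionally independent copy of $Y$. The Cauchy--Schwarz inequality gives
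$$\sqrt h/C\leq E[(Y-Y')^2|\F_{t-h}]\leq C\sqrt h\,P(Y\neq0|\F_{t-h})^{1/2}.$$
Thus $P(Y=0|\F_{t-h})$ stays below a constant smaller than $1$. By continuity of $u$ and martingale convergence, it tends to $1_{\{Y=0\}}$ as $h\downarrow0$. Hence $P(Y=0)=0$. $\blacksquare$

\vskip 0.3cm
In the next three lemmas, $(u^k,b^k)$ are pairs converging in law to a pair $(u,b)$. Uniformly bounded random fields $V^k$ on $Q$ are called {\it negligible} if $\int_Q\psi V^k\to0$ in probability for every $\psi\in C(Q)$.

\begin{lemma}\label{negl}
Let $F$ be regular.

(a) If $b^k_j\leq F(\xi^k)+V^k$ with $V^k$ negligible, then $b_j\leq F(\xi)$ almost everywhere. The same holds for lower bounds.

(b) If $V^k$ is adapted and uniformly bounded, and $h_k\to0$, then the fields $V^k(t,x)-E[V^k(t,x)|\F_{(t-h_k)^+}]$ are negligible.

(c) If $\tilde\xi^k-\xi^k\to0$ uniformly in probability, then $E\int_Q|F(\tilde\xi^k)-F(\xi^k)|\to0$. Likewise $E\int_Q|F_k(\xi^k)-F(\xi^k)|\to0$ if $F_k\to F$ boundedly, and locally uniformly outside a thin set.
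\end{lemma}
\noindent{\bf Proof}. (a) For continuous $\psi\geq0$, the functional $\int_Q\psi(b_j-F(\xi))$ is almost surely continuous under the limit law. So it is non-positive under that law. Let $\psi$ run through a countable dense set.

(b) The values of the difference at times more than $h_k$ apart are orthogonal in $L^2(P)$. Its integral against $\psi$ therefore has second moment $O(h_k)$.

(c) Let $N_r$ be the closed $r$-neighbourhood of the thin set concerned. Then $\limsup_kE\int_Q1_{N_r}(\xi^k)\leq E\int_Q1_{N_r}(\xi)$, which tends to $0$ with $r$. Outside $N_r$ use tightness, together with local uniform continuity or convergence. $\blacksquare$

\begin{lemma}\label{cutlemma}
In Example \ref{cut}, suppose that $\eps_k\to0$ and that the law of $(u^k,b^k)$ lies in $\M(K^{\eps_k})$. Then the law of $(u,b)$ lies in $\M(K)$.
\end{lemma}
\noindent{\bf Proof}. For $\Phi(\xi,\theta)$ periodic in $\theta$, let $\bar\Phi(\xi)=\int_0^1\Phi(\xi,\theta)d\theta$. By Lemma \ref{negl}(a) it suffices to show that
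\begin{equation}\label{young}
\Phi(\xi^k,\zeta^k/\eps_k)-\bar\Phi(\xi^k)\quad\hbox{is negligible}
\end{equation}
for $\Phi=1_D(\xi)1_{\{w_{l-1}(\xi)<\{\theta\}<w_l(\xi)\}}$. The discontinuities of $\Phi$ are null for the product of $d\theta$ with the mean occupation measure of $\xi$. So $\Phi$ lies between two bounded continuous functions whose difference has arbitrarily small integral for this measure. By tightness and trigonometric approximation, we may then assume that $\Phi=\phi(\xi)\exp(2\pi\sqrt{-1}\,n\theta)$, with $n\neq0$ and $\phi$ bounded and continuous.

In (S.2) and (S.3), (\ref{young}) is now the Riemann--Lebesgue lemma, which is uniform on compact subsets of $C(Q)$. In (S.1), replace $\phi(\xi^k(t,x))$ by $\phi(\xi^k(t-\eps_k,x))$. Given $\F_{t-\eps_k}$, the variable $\zeta^k(t,x)/\eps_k$ is Gaussian with a deterministic variance tending to infinity. The conditional expectation of the exponential thus tends to $0$, and Lemma \ref{negl}(b) applies. $\blacksquare$

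\vskip 0.3cm
The next lemma measures the bias described in the introduction.

\begin{lemma}\label{osclemma}
In Example \ref{osc}, suppose that $\eps_k\to0$ and that the law of $(u^k,b^k)$ lies in $\M(K^{\eps_k})$. Then the law of $(u,b)$ lies in $\M(K)$.
\end{lemma}
\noindent{\bf Proof}. We shall find fields $\pi^k$ satisfying (\ref{pi}) such that
\begin{equation}\label{goal}
1_D(\xi^k)\big(\chi(u^{k,i}/\eps_k)-\pi^k\big)\quad\hbox{is negligible}.
\end{equation}
The endpoints of $K^\eps$ on $D$ are affine in $\chi$, so Lemma \ref{negl}(a) then gives the result. We drop the index $k$.

\vskip 0.3cm
\noindent{Step 1}. Rescaling and localization.

\vskip 0.2cm
Put $\vartheta=1+\frac12(\beta+\beta')\geq\frac78$ and $\kappa=(\beta-\beta')/(2\vartheta)$. The field
$$U(t,x)=\eps^{-1}u^i(\eps^4\vartheta^{-2}t,\eps^2\vartheta^{-1}x)$$
is a stochastic convolution as in (\ref{pair}), on a circle of length $\ell=\vartheta\eps^{-2}$. Its noise intensity is $1+\rho$, where $\rho=b_i/\vartheta-1$ is bounded. Wherever $\xi\in D$, we have
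\begin{equation}\label{inD}
|\rho-\kappa\cos U|\leq2e,\qquad|\rho|\leq2\lambda,\qquad|\kappa|\leq\textstyle\frac47\lambda .
\end{equation}
From now on, times, places and heat kernels refer to the rescaled circle.

For a finite signed measure $\nu$, let $v_\nu(r)=\int_0^r\|P_s\nu\|_2^2ds$. For $s\leq t_1$, the process $m_s=\langle U(s),P_{t_1-s}\nu\rangle$ is a martingale. Apply It\^o's formula to $e^{-v_\nu(t_1-s)/2}\cos m_s$. For $t'<t_1$ this gives
\begin{eqnarray}
&&E[\cos\langle U(t_1),\nu\rangle|\F_{t'}]=e^{-v_\nu(t_1-t')/2}\cos m_{t'}\nonumber\\
&&\quad-\frac12E\Big[\int_{t'}^{t_1}e^{-v_\nu(t_1-s)/2}\cos m_s\int(P_{t_1-s}\nu)^2\rho(s,\cdot)\,ds\Big|\F_{t'}\Big].\qquad\label{ito}
\end{eqnarray}
The kernel $\frac12e^{-v_\nu(r)/2}(P_r\nu)(y)^2$ in the last term has total mass at most $1$.

Fix $R,R'\geq1$. For a point $(t,x)$, let $t_0=t-R-R'$ and $A=\{\xi(t_0,x)\in D\}$. Points with $t_0<0$ form a vanishing part of $Q$ and are ignored. Write $o(1)$ for any quantity whose absolute value, multiplied by $1_A$ and averaged over $\Omega\times Q$, tends to $0$ as $k\to\infty$.

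A fixed rescaled displacement tends to zero in the original variables. By tightness and Lemma \ref{negl}(c), the indicator of $\{\xi(t-r,x+y)\notin D\}$ is $o(1)$ for fixed $r,y$. On the time window $[t_0,t]$, the kernels used below converge in $L^1(dr\,dy)$ to their counterparts on $\R$. By dominated convergence, we may therefore use (\ref{inD}) throughout this window at the cost of $o(1)$.

\vskip 0.3cm
\noindent{Step 2}. The first-order term.

\vskip 0.2cm
Apply (\ref{ito}) with $\nu=\delta_x$, $t_1=t$ and $t'=t-R$, and then condition on $\F_{t_0}$. Replace $\rho$ by $\kappa\cos U$, and write the product of the two cosines as a sum. We obtain
\begin{equation}\label{first}
E[\cos U(t,x)|\F_{t_0}]=-\frac\kappa4\int_0^R\!\!\int e^{-v(r)/2}p_r(y)^2(I^++I^-)\,dy\,dr+\Theta ,
\end{equation}
where $|\Theta|\leq2e+e^{-v(R)/2}+o(1)$ and
$$I^\pm=E[\cos\langle U(t-r),\nu^\pm\rangle|\F_{t_0}],\qquad\nu^\pm=P_r\delta_x\pm\delta_{x+y}.$$
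Now apply (\ref{ito}) to $\nu^\pm$, with $t_1=t-r$ and $t'=t_0$. This interval has length at least $R'$. The last term of (\ref{ito}) is at most $2\lambda+o(1)$ in absolute value. Since $v_{\nu^+}\geq v_{\delta_{x+y}}$,
$$|I^+|\leq2\lambda+e^{-v(R')/2}+o(1).$$
The Fourier transform of $\nu^-$ at frequency $\eta$ is at most $|\eta|(\sqrt r+|y|)$ in modulus, and it vanishes at $\eta=0$. Hence, uniformly in $\ell$, and also on $\R$,
$$\int_{R'}^\infty\|P_s\nu^-\|_2^2\,ds\leq C(r+y^2)/\sqrt{R'} .$$
Up to a constant, this bounds $E\,m_{t_0}^2$. Up to $o(1)$, it also bounds the difference between $v_{\nu^-}(t-r-t_0)$ and $v^*(r,y)$. It follows that
$$|I^--e^{-v^*(r,y)/2}|\leq2\lambda+\Theta'+o(1),\qquad E\Theta'\leq C(1+r+y^2)R'^{-1/4}.$$

\vskip 0.1cm
\noindent{Step 3}. Conclusion.

\vskip 0.2cm
Insert these estimates in (\ref{first}) and recall (\ref{c}). On $A$ we get
$$\Big|E[\cos U(t,x)|\F_{t_0}]+\frac{c\kappa}2\Big|\leq2e+2\lambda|\kappa|+\Theta'' .$$
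The average of $1_A\Theta''$ vanishes if we let first $k$, then $R'$, then $R$ tend to infinity. Also
$$\lambda|\kappa|+\Big|\frac{c\kappa}4-\frac c8(\beta-\beta')\Big|\leq\Big(\frac47+\frac1{14}\Big)\lambda^2\leq\lambda^2 .$$
Choose $R=R_k$ and $R'=R_k'$ by a diagonal procedure, so that $(R_k+R'_k)\eps_k^4\to0$ and the average of $1_A\Theta''$ tends to $0$. Let $\pi^k$ be the point of the interval (\ref{pi}) nearest to $E[\chi(U(t,x))|\F_{t_0}]$. On $A$, these two fields differ by $o(1)$. Parts (b) and (c) of Lemma \ref{negl} now give (\ref{goal}). $\blacksquare$

\vskip 0.3cm
Combining Lemmas \ref{cutlemma} and \ref{osclemma} with the compactness of $\M$, we see that for either refinement and every $\gamma>0$,
\begin{equation}\label{incl}
J(K^\eps)\subset J(K)+[-\gamma,\gamma]\qquad\hbox{for all sufficiently small }\eps .
\end{equation}

We turn to the kicks. Let ${\rm dist}$ be a metric for the weak$^*$ topology of $L^\infty(\R^3)$ on the set of coefficients.

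\begin{proposition}\label{kicks}
Let $\bar a$ be a regular coefficient and $\gamma>0$. There exist $\tau<\gamma$ and $\varrho>0$ with the following property. For every coefficient $a$ with ${\rm dist}(a,\bar a)\leq\varrho$, the pair $(u^\tau,b^\tau)$ associated with $a$ satisfies
$$J(u^\tau,b^\tau)\in J(\{\bar a\})+[-\gamma,\gamma].$$
\end{proposition}
\noindent{\bf Proof}. Fix $\tau$. Let $\psi$ be $1$-Lipschitz on $Q$ with $|\psi|\leq1$, and put
$$Y_l=\int_{t_l}^{t_{l+1}}\!\int_\T\psi\,(a-\bar a)(\xi^\tau)\,dy\,ds .$$
This variable is $\F_{t_l}$-measurable and $|Y_l|\leq C\tau$.

Let $l\geq1$. Given $\F_{t_{l-1}}$, the vector $u^\tau(t_l,y)$ is Gaussian with independent components. Its variances are bounded above and below by positive constants depending on $\tau$. They are equicontinuous in $y$, being integrals of a bounded function against translates of the integrable kernel $p^2$. Its mean is $P_\tau u^\tau(t_{l-1})(y)$. On the event $\{\sup|u^\tau(t_{l-1})|\leq1/\tau\}$, the mean ranges over a compact subset of $C(\T;\R^d)$.

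On this event, therefore, $E[Y_l|\F_{t_{l-1}}]$ is the integral of $a-\bar a$ against a function in a compact subset of $L^1(\R^3)$ that depends only on $\tau$. Bounded weak$^*$ convergence is uniform on such sets. So there is $\varrho(\tau)>0$ such that ${\rm dist}(a,\bar a)\leq\varrho(\tau)$ implies $|E[Y_l|\F_{t_{l-1}}]|\leq\tau^2$ on this event, for all $l\geq1$ and all $\psi$.

Suppose the proposition fails. Then there are $\tau_k\to0$ and coefficients $a^k$ with ${\rm dist}(a^k,\bar a)\leq\varrho(\tau_k)$ that violate its conclusion. By Lemma \ref{compact} we may assume that the corresponding pairs converge in law. The probability that $\sup_Q|u^{\tau_k}|>1/\tau_k$ tends to $0$. The martingale $\sum_l(Y_l-E[Y_l|\F_{t_{l-1}}])$ has second moment $O(\tau_k)$. Hence $(a^k-\bar a)(\xi^{\tau_k})$ is negligible. By parts (c) and (a) of Lemma \ref{negl}, the limit law lies in $\M(\{\bar a\})$. This contradicts the continuity of $J$. $\blacksquare$

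\vskip 0.3cm
Next we combine $m$ oscillations into an amplifier. In the following lemma, a pair of variances is recorded by its {\it excess} over $(1,1)$, and $H=H_2$ is understood in these coordinates. Let $[y,e]$ be the square with centre $y\in\R^2$ and half-side $e$. Put
$$M=\frac{4^m}2,\quad q_j=\frac23(1-4^{-j}),\quad q=q_m,\quad G=\frac c8\sum_{j=1}^m\Big(1-\frac{q_{j-1}}2\Big)\geq\frac{cm}{12},$$
$$L=\frac12\begin{pmatrix}G&q\\q&0\end{pmatrix},\qquad L_0=\frac12\begin{pmatrix}0&q\\q&0\end{pmatrix}.$$

\begin{lemma}\label{amp}
For $y=(y_1,y_2)$ and $e\geq0$, define
$$S=[(y_2,y_1),e],\qquad B_0=\{(M,0)\},\qquad B_j=H(S,\textstyle\frac12B_{j-1}),\quad1\leq j\leq m.$$
There are $r_0,C_0>0$, depending only on $m$, such that if $r=|y|+e\leq r_0$, then these boxes are well defined and
$$\textstyle\frac12B_m+(-\frac14,0)\subset[Ly,(m+1)e+C_0r^2].$$
\end{lemma}
\noindent{\bf Proof}. We show by induction that every $(\alpha,\beta)\in B_j$ satisfies
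\begin{eqnarray*}
&&|\beta-q_jy_1|\leq e+Cr^2,\\
&&\Big|\alpha-M4^{-j}\Big(1+\frac{cy_1}4\sum_{l=1}^j\Big(1-\frac{q_{l-1}}2\Big)\Big)-q_jy_2\Big|\leq(1+4jM4^{-j})e+Cr^2 .
\end{eqnarray*}
This is clear for $j=0$. Assume it for $j-1$. The parameter $\lambda$ of Example \ref{osc} is then $O(r)$, so $B_j$ is defined when $r$ is small. Every weight allowed by (\ref{pi}) satisfies
$$\Big|\frac12-\pi-\frac c8\Big(1-\frac{q_{j-1}}2\Big)y_1\Big|\leq2e+Cr^2 .$$
In particular $\pi=\frac12+O(r)$. Let $(\alpha_S,\beta_S)\in S$ and $(\alpha',\beta')\in B_{j-1}$. Since $\alpha'=M4^{1-j}+O(r)$, the coordinates of $\pi(\alpha_S,\beta_S)+\frac12(1-\pi)(\alpha',\beta')$ are
\begin{eqnarray*}
\alpha&=&\textstyle\frac12\alpha_S+\frac14\alpha'+2M4^{-j}(\frac12-\pi)+O(r^2),\\
\beta&=&\textstyle\frac12\beta_S+\frac14\beta'+O(r^2).
\end{eqnarray*}
As $q_j=\frac12+\frac14q_{j-1}$, both bounds follow for these points, and hence for the smallest box containing them.

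For $j=m$ we have $M4^{-m}=\frac12$. So $B_m$ lies in the square with centre $(\frac12+Gy_1+qy_2,\,qy_1)$ and half-side $(1+2m)e+Cr^2$. $\blacksquare$

\vskip 0.3cm
The gain $G$ is of order $m$, and so is the factor multiplying the error $e$. The errors will be quadratic in the signal, so they are harmless once $G^2$ is much larger than $m$.

\begin{theorem}\label{main}
In each of the settings (S.1), (S.2), (S.3) there is a coefficient $a$ satisfying (H.1) and (H.2), with the following property. Along two sequences $\tau\to0$, the kicked processes $X^\tau$ converge in law, in the Skorokhod space of $C(\T;\R^d)$-valued paths on $[0,1]$, to weak solutions $u$ and $\tilde u$ of (\ref{eq:spde}) such that
$$E\Big(\int_\T u^1(1,x)\,dx\Big)^2\neq E\Big(\int_\T\tilde u^1(1,x)\,dx\Big)^2 .$$
In particular, uniqueness in law fails for (\ref{eq:spde}).
\end{theorem}
\noindent{\bf Proof}. The coefficient is built in generations $g=0,1,2,\dots$. We proceed in four steps.

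\vskip 0.3cm
\noindent{Step 1}. Choice of the parameters.

\vskip 0.2cm
The matrix $L$ is symmetric. Its norm is its largest eigenvalue $\mu$, and $\mu\geq G/2\geq cm/24$. Fix $m$ so large that $\mu\geq100$ and $\mu^2\geq8(m+1)$. Let $\omega$ be the corresponding unit eigenvector with positive entries. Since $\omega_2/\omega_1=q/(2\mu)$, we have $\omega_1>\frac12$.

Put $C_1=24C_0$. Fix $\delta>0$ with $\delta\leq\frac18$, $3\delta\leq r_0$ and $C_1\delta\leq\frac1{100}$. Define
$$f_g=(-1)^g\delta\mu^{-g}\omega,\qquad\bar y_g=\sum_{l\geq g}L_0^{l-g}f_l,\qquad e_g=C_1\delta^2\mu^{-2g},\qquad\gamma_g=\frac{2^{-g}\delta}{100}.$$
As $\|L_0\|\leq\frac13$,
\begin{equation}\label{plain}
\bar y_g=L_0\bar y_{g+1}+f_g,\qquad|\bar y_g-f_g|\leq\delta\mu^{-g}/100 .
\end{equation}
Let ${\cal Y}_g$ be a finite $(e_g/2)$-dense subset of the closed ball of radius $2\delta\mu^{-g}$ about $0$. For $y\in{\cal Y}_{g+1}$, let $S(y)$ and $B_j(y)$ be the boxes of Lemma \ref{amp} with $e=e_{g+1}$. Put $T_g=(-\frac12,0)+2f_g$. Since $(m+1)e_{g+1}+9C_0\delta^2\mu^{-2g-2}\leq e_g/2$, that lemma gives
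\begin{equation}\label{onegen}
\textstyle\frac12B_m(y)+\frac12T_g\subset[Ly+f_g,\,e_g/2].
\end{equation}

\vskip 0.1cm
\noindent{Step 2}. The induction.

\vskip 0.2cm
Let $i_g=1$ for even $g$ and $i_g=2$ for odd $g$. Let $\iota_g(y)$ be the pair of variances with entry $1+y_1$ in position $i_g$ and $1+y_2$ in the other position. Note that $\iota_g(S(y))=\iota_{g+1}([y,e_{g+1}])$.

At the start of generation $g$ we are given an open set $Z_g\subset\R$, a region $D_g\subset Z_g\times\R^2$, and a regular coefficient $\bar a_g$ equal to $\iota_g(\bar y_g)$ on $D_g$. Initially $Z_0=\R$, $D_0=\R^3$ and $\bar a_0=\iota_0(\bar y_0)$. For $y\in{\cal Y}_g$, let $K_g[y]$ be the constraint equal to $\iota_g([y,e_g])$ on $D_g$ and to $\{\bar a_g\}$ elsewhere.

First apply Proposition \ref{kicks} to $\bar a_g$ and $\gamma_g$, and call the resulting numbers $\tau_g$ and $\varrho_g$.

For $y\in{\cal Y}_{g+1}$, let $K_g'[y]$ be equal to $\iota_g(\frac12B_m(y)+\frac12T_g)$ on $D_g$ and to $\{\bar a_g\}$ elsewhere. We refine it by the following $2m+2$ operations. Each has its own scale, which will not depend on $y$. All boxes are read through $\iota_g$.

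\vskip 0.2cm
(i) Cut $D_g$ with weights $\frac12,\frac12$ at a scale $\eps_g$. The first part, called $R_m$, receives $B_m(y)$. The second receives $T_g$. If $g\geq1$, we take $1/\eps_g$ to be a multiple of $2/\eps_{g-1}$. Put
$$Z_{g+1}=Z_g\cap\{0<\{\zeta/\eps_g\}<\textstyle\frac12\},\qquad O_g=Z_g\cap\{\frac12<\{\zeta/\eps_g\}<1\}.$$

(ii) For $j=m,m-1,\dots,1$, perform two operations on $R_j$. First use an oscillation in the coordinate $i_{g+1}$ to replace $B_j(y)$ by
$$\chi S(y)+(1-\chi)\textstyle\frac12B_{j-1}(y).$$
Then cut $R_j$ with weights $\chi$, $\frac12(1-\chi)$, $\frac12(1-\chi)$. The three parts receive $S(y)$, $B_{j-1}(y)$ and $(0,0)$. Call the second part $R_{j-1}$. Let $D_{g+1}$ be the union of the $m$ parts that receive $S(y)$. It is contained in $R_m\subset Z_{g+1}\times\R^2$.

(iii) This is a smoothing operation, described below.

\vskip 0.2cm
We apply (i) and (ii) also to the coefficient $\bar a_g$. In doing so, we replace $S(y)$ by the point $\tilde y$ obtained by exchanging the entries of $\bar y_{g+1}$. We replace $B_j(y)$ by the point $\bar b_j$, where
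$$\bar b_0=(M,0),\qquad\bar b_j=\textstyle\frac12\tilde y+\frac14\bar b_{j-1}.$$
This is consistent, because (\ref{plain}) gives $\frac12\bar b_m+\frac12T_g=L_0\bar y_{g+1}+f_g=\bar y_g$. All values lie in $\Gamma^2$. By the Riemann--Lebesgue lemma, the coefficient after each operation tends weak$^*$ to the coefficient before it, as the scale tends to $0$.

After (i) and (ii), every constraint reduces on $O_g\times\R^2$ to the value of the current coefficient. Operation (iii) replaces this value, on $O_g\times\R^2$ only, by the convolution of the current coefficient with a smooth compactly supported mollifier on $\R^3$. As its radius tends to $0$, we again have weak$^*$ convergence. By Lemmas \ref{compact} and \ref{negl}, (\ref{incl}) holds for this operation too.

Call the resulting coefficient $\bar a_{g+1}$. The constraint obtained from $K'_g[y]$ is exactly $K_{g+1}[y]$. The set ${\cal Y}_{g+1}$ is finite. So we can choose the $2m+2$ scales one after another, each small enough, to ensure that
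\begin{eqnarray}
J(K_{g+1}[y])&\subset&J(K'_g[y])+[-\gamma_g,\gamma_g],\qquad y\in{\cal Y}_{g+1},\label{step}\\
{\rm dist}(\bar a_{g+1},\bar a_g)&\leq&2^{-g-1}\min_{n\leq g}\varrho_n .\label{dist}
\end{eqnarray}

\vskip 0.1cm
\noindent{Step 3}. The coefficient and its kicked equation.

\vskip 0.2cm
Generations after the $g$th change nothing on $O_g\times\R^2$. Set $a=\bar a_{g+1}$ there. Let $Z=\R\setminus\bigcup_gO_g$, and set $a=(1,1)$ on $Z\times\R^2$. The set $Z$ is closed. It is null, because $Z_g$ has density $2^{-g}$ and contains $Z$ up to a countable set. Thus $a$ satisfies (H.1) and (H.2), and it is regular by Lemma \ref{thin}. Moreover $\bar a_g\to a$ almost everywhere, so (\ref{dist}) gives
\begin{equation}\label{close}
{\rm dist}(a,\bar a_n)\leq\varrho_n\qquad\hbox{for every }n.
\end{equation}

Consider the kicked equation with this coefficient. By tightness and (\ref{interp}), both $X^\tau-u^\tau$ and the difference between $\xi^\tau$ and the field $\xi$ of $u^\tau$ tend to $0$ uniformly in probability. Since $b^\tau=a(\xi^\tau)$, Lemma \ref{negl} shows that every limit point of $(u^\tau,b^\tau)$ as $\tau\to0$ is a weak solution of (\ref{eq:spde}).

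\vskip 0.3cm
\noindent{Step 4}. Even and odd generations give different limits.

\vskip 0.2cm
Fix $n$. Define $\hat y_n=\bar y_n$ and $\hat y_g=L\hat y_{g+1}+f_g$ for $g<n$. Then
$$\hat y_g=\delta\mu^{-g}\omega\sum_{l=g}^n(-1)^l+L^{n-g}(\bar y_n-f_n).$$
By (\ref{plain}),
\begin{equation}\label{orbit}
|\hat y_g|\leq1.01\,\delta\mu^{-g},\qquad|\hat y_0-\delta\omega1_{\{n\ {\rm even}\}}|\leq\delta/100 .
\end{equation}
Choose $y^n\in{\cal Y}_n$ within $e_n/2$ of $\bar y_n$. Then, for $g=n-1,\dots,0$, choose $y^g\in{\cal Y}_g$ within $e_g/2$ of $Ly^{g+1}+f_g$. These choices are possible and satisfy $|y^g-\hat y_g|\leq e_g$. Indeed, by induction $Ly^{g+1}+f_g$ lies within $\mu e_{g+1}\leq e_g/2$ of $\hat y_g$, and hence in the ball of radius $2\delta\mu^{-g}$.

We have $\M(\{\bar a_n\})\subset\M(K_n[y^n])$. By (\ref{onegen}), also $\M(K'_g[y^{g+1}])\subset\M(K_g[y^g])$. Use (\ref{close}) and Proposition \ref{kicks}, and then (\ref{step}) for $g=n-1,\dots,0$. Since $\sum_g\gamma_g=\delta/50$, we get
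$$J(u^{\tau_n},b^{\tau_n})\in J(K_0[y^0])+[-\delta/50,\delta/50].$$
Under $K_0[y^0]$, the field $b_1$ lies within $e_0\leq\delta/100$ of $1+y^0_1$ on all of $Q$. Together with (\ref{orbit}), this gives
$$\big|J(u^{\tau_n},b^{\tau_n})-1-\delta\omega_11_{\{n\ {\rm even}\}}\big|\leq\delta/20 .$$
By Lemma \ref{compact}, the pairs converge in law along a subsequence of even $n$ and along a subsequence of odd $n$. By Step 3, both limits are weak solutions, and $X^{\tau_n}$ converges to them. Their values of $J$ differ by at least $\delta/2-\delta/10>0$. In view of (\ref{J}), the theorem is proved. $\blacksquare$

\begin{remark}
\rm The amplifier uses two components, whose roles alternate, and a very large ellipticity ratio. It does not decide the case of a scalar equation with a Borel coefficient, nor that of an autonomous system with two components.
\end{remark}

\begin{example}
Diffusions in the plane
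\end{example}
Consider the stochastic differential equation
\begin{equation}\label{sde}
dY^i_t=\sqrt{a_i(t,Y^1_t,Y^2_t)}\,dW^i_t,\qquad i=1,2,\qquad Y_0=0,
\end{equation}
on $[0,1]$, where $W$ is a planar Brownian motion. This is the setting (S.2) with $\T$ replaced by a single point, so that $p_t=1$ and $P_t$ is the identity. The kicked equation becomes the Euler scheme
\begin{equation}\label{euler}
Y^{\tau,i}_{t_{l+1}}=Y^{\tau,i}_{t_l}+\int_{t_l}^{t_{l+1}}\sqrt{a_i(s,Y^\tau_{t_l})}\,dW^i_s .
\end{equation}

We check the results above in this case. Lemma \ref{compact} holds with the moment bound $C_n|t-s|^{n/2}$. In Lemma \ref{thin}, the conditional variance is of order $h$ and the fourth moment of order $h^2$, which leads to the same conclusion. Lemmas \ref{negl} and \ref{cutlemma} and Proposition \ref{kicks} need no change.

In Lemma \ref{osclemma}, use the rescaling $U(t)=\eps^{-1}Y^i(\eps^2t/\vartheta)$ and omit the integrals in $y$. Now $v(r)=r$, the measure $\nu^+$ has mass $2$, and $\nu^-=0$. So $v^*=0$ and $I^-=1$, and the proof goes through with
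$$c=\frac12\int_0^\infty e^{-r/2}dr=1.$$
Lemma \ref{amp} and the construction use only these results and the bounds $0<c\leq1$. The proof of Theorem \ref{main} therefore gives the following.

\begin{theorem}\label{plane}
There are Borel functions $a_1,a_2$ on $[0,1]\times\R^2$, bounded away from zero and infinity, such that (\ref{sde}) has two weak solutions with different values of $E(Y^1_1)^2$. The functions $a_i(t,\cdot)$ are smooth with bounded derivatives for every $t$, and $a$ is jointly smooth outside a closed null set of times. Both solutions are limits in law of the scheme (\ref{euler}) along sequences $\tau\to0$.
\end{theorem}

By the uniqueness theorems recalled in the introduction, the dimension in Theorem \ref{plane} cannot be lowered, and the dependence on time cannot be removed.

\end{document}
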